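\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathfrak N}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
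\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SD}{SD}

\begin{document}
\title[Strange duality on regular surfaces]{Virtual Serre Duality and Strange Duality\\ in Higher Rank on Regular Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective surface $S$ with $H^1(\oo_S)=0$ and any two ranks $2\le r\le s$, we prove Le Potier's strange duality for moduli spaces of stable sheaves on $S$, in a range containing a positive proportion of the orthogonal pairs with large first Chern class. Nothing is assumed about the geometric genus or the Kodaira dimension. We also show that the theta bundle has no higher cohomology on a suitable, possibly singular, stack of sheaves. Both results come from the trace map of a virtually smooth space of pairs.
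\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth complex projective surface with $H^1(\oo_S)=0$, and let $H$ be an ample line bundle. Let $e$ and $v$ be classes of sheaves with $\chi(v\otimes e)=0$, and denote by $M(e)$ and $M(v)$ the moduli spaces of slope stable sheaves. If the slope of $v\otimes e$ is large, the condition $H^0(V\otimes E)\neq0$ defines a section $\theta$ of a line bundle $\Theta_e\boxtimes\Theta_v$ on $M(v)\times M(e)$, and hence a linear map
$$\SD:H^0(M(v),\Theta_e)^\vee\longrightarrow H^0(M(e),\Theta_v).$$
Le Potier's strange duality problem asks when $\SD$ is an isomorphism; see \cite{MO2} for a survey. The Euler characteristics of these line bundles are the $K$-theoretic Donaldson invariants of \cite{GNY}. They were a principal motivation for the virtual Riemann--Roch theorem of Fantechi and G\"ottsche \cite{FG}.

The main result of this paper is Theorem \ref{main}. Fix ranks $2\le r\le s$ and line bundles $L_1,L_2$. Let $e$ have rank $r$ and determinant $L_1$, and let $v$ have rank $s$ and determinant $L_2\otimes H^m$, with $m>0$. We show that there is a constant $C$ such that \emph{$\SD$ is an isomorphism whenever the discriminant of $e$ satisfies}
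$$Cm\le\Delta(e)\le m^2/C.$$
Orthogonality forces $\Delta(e)+\Delta(v)\sim m^2H^2/2s^2$, so this is a positive proportion of the possible values. In this range the two spaces of sections therefore have the same dimension, and both are spanned by theta divisors. The surface may be of general type with arbitrary $p_g$, and the moduli spaces may be singular. We do not treat the remaining discriminants, ranks $0$ and $1$, or irregular surfaces.

For curves, strange duality was proved by Belkale \cite{Be} and Marian--Oprea \cite{MO1}. For surfaces, the case of two Hilbert schemes of points is in \cite{MO2}. In higher rank there are results for rational surfaces \cite{Da,Ab,Yu}, for generic K3 and abelian surfaces \cite{MOY,BMOY}, and for elliptic surfaces \cite{Ma}; they use exceptional bundles, quivers or Fourier--Mukai transforms. The closest to our approach is the finite Quot scheme method of \cite{MO1}, which was brought to del Pezzo surfaces by Bertram, Goller and Johnson \cite{BGJ} and developed in \cite{Jo,GL}. Suppose that a bundle $W$ has finitely many, unobstructed, presentations $0\to V_i^\vee\to W\to E_i\to0$. Then the matrix $\theta(V_i,E_j)$ is diagonal and invertible, and one tries to compare its size with a Verlinde number. We take the use of $W$ from these papers.

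When $p_g>0$ that method does not apply. The obstruction space surjects onto $H^2(\oo_S)$, so the virtual class is zero, and by \cite{FG} so are all virtual holomorphic Euler characteristics. However the trace map which underlies the virtual Serre duality of \cite{FG} is not zero. We use it to pair sections of $\Theta_e$ with sections of $\Theta_v$, and we show that $\theta$ is a reproducing kernel for this pairing. No Verlinde formula is needed.

If $r\neq s$, the dualizing sheaf differs from the product of the two theta bundles by a line bundle which is visible only on the derived structure. To remove this discrepancy we prove a vanishing theorem for $\Theta_v$ (Theorem \ref{vanish}). Its proof uses no information on the singularities beyond their being local complete intersections. The idea is to add to $W$ an acyclic complex, twisted by a derived line bundle, and to let its differential go to zero.

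Sections \ref{back} and \ref{serre} contain the formal tools, Section \ref{pairs} constructs the spaces of pairs, and Section \ref{sd} proves the main theorems. The dimension estimates are in the Appendix.

\section{Background material}\label{back}

\subsection{Conventions}
We work over $\C$. We write $K$ for the canonical class of $S$, $h=H^2$, and $\pi$ for a projection $T\times S\to T$. A \emph{class} consists of a rank, a determinant and an Euler characteristic. We put $\deg G=c_1(G)H$ and, in positive rank,
$$\nu(G)=\frac{c_1(G)}{\rk G},\qquad \mu(G)=\frac{\nu(G)H}{h},\qquad \Delta(G)=\frac{\nu(G)^2}2-\frac{\ch_2(G)}{\rk G}.$$
With $P(x)=\chi(\oo_S)+x(x-K)/2$, Riemann--Roch reads
$$\chi(G,G')=\rk G\,\rk G'\,\big(P(\nu(G')-\nu(G))-\Delta(G)-\Delta(G')\big).$$
We denote by $\mu_{\min}(G)$ the least slope of a nonzero torsion free quotient of $G$; it is $+\infty$ if $G$ is torsion. Unless otherwise stated, stability of sheaves means slope stability. Duals, tensor products, fibre products and zero loci are derived. Our virtually smooth spaces are quasi-smooth derived algebraic spaces; for their relation to obstruction theories see \cite{STV}.

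\subsection{Moduli spaces}\label{moduli}
Let $g$ be a class of rank at least $2$ with large discriminant. By theorems of Gieseker--Li and O'Grady, the Gieseker moduli space $\ov M(g)$ is irreducible and normal, and the stack of stable sheaves has the expected dimension $p_g-\chi(g,g)$ \cite[Chapter 9]{HL}. The complement of $M(g)$ in $\ov M(g)$ has codimension at least $2$ (see also Lemma \ref{decomp}). The sheaves which are not locally free have codimension at least $\rk g-1$ in $M(g)$; this follows by passing to double duals and using \cite{EL}. Thus a line bundle on $M(g)$ has a finite dimensional space of sections, which is also that of any extension to $\ov M(g)$. We do not distinguish it from its pullback to the stack of stable sheaves.

\subsection{The determinant of cohomology}
For a perfect complex $G$ on $T\times S$ put $\DD(G)=(\det R\pi_*G)^{-1}$. If $\KK$ is a perfect complex of rank $0$ and amplitude $[0,1]$, then $(\det\KK)^{-1}$ has a canonical section $\theta$, locally the determinant of the differential. The line bundle $\Theta_v$ is $\DD(V_*\otimes\EE)$, where $V_*$ is a fixed sheaf of class $v$ and $\EE$ is the universal sheaf. One defines $\Theta_e$ in the same way.

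\subsection{Derived line bundles}\label{picard}
Choose a basis $\sigma_1,\dots,\sigma_{p_g}$ of $H^2(\oo_S)$. Let $\Lambda$ be the spectrum of the exterior algebra on generators $\eta_1,\dots,\eta_{p_g}$ of degree $-1$. It is quasi-smooth, with one point. For $c\in\C$ we have a line bundle $\ell^c=\exp(c\sum\eta_i\sigma_i)$ on $\Lambda\times S$. We denote its pullback by $\eta:T\to\Lambda$ by $\ell_\eta^c$.

As $H^1(\oo_S)=0$, each component of the derived Picard stack of $S$ is $B\mathbb G_m\times\Lambda$. We say that a family has \emph{fixed determinant} if its determinant \cite{STV} is identified with an exterior product of line bundles from $S$ and from the base. Every family $G$ of a given class of rank $\rho>0$ is then canonically of the form $\ov G\otimes\ell_\ve^{1/\rho}$, where $\ov G$ has fixed determinant and $\ve$ is a map to $\Lambda$. The derived stack of sheaves of class $g$ with fixed determinant is quasi-smooth, of virtual dimension $p_g-\chi(g,g)$.

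For a perfect complex $G$ on $T\times S$, let $\kappa_i(G)\in H^2(T,\oo_T)$ be minus the trace of $\sigma_i$ acting on $R\pi_*G$. It is additive in $G$ and commutes with base change.

\begin{Lemma}\label{twist}
\begin{enumerate}
\item We have $\kappa_i(G^\vee)=\kappa_i(G)$ and $\kappa_i(G\otimes G')=\rk G\,\kappa_i(G')+\rk G'\,\kappa_i(G)$. In particular $\kappa_i$ vanishes on line bundles.
\item For $\eta:T\to\Lambda$ we have $\DD(G\otimes\ell_\eta^c)\simeq\DD(G)\otimes\exp\big(c\sum\eta_i\kappa_i(G)\big)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The Chern character in Hochschild homology relative to $T$ takes values in $\bigoplus_{p,q} H^{p-q}(T,\oo_T)\otimes H^q(S,\Omega^p)$. It is multiplicative, and dualizing multiplies its $(p,q)$ component by $(-1)^p$. By functoriality of traces \cite{BN,KP}, the trace of $\sigma_i$ on $R\pi_*G$ is $\int_S\sigma_i\ch(G)\operatorname{td}(S)$. So it is a fixed linear function of the $(2,0)$ component. Since $H^0(\Omega^1)=0$, the $(2,0)$ component of a product involves only the $(2,0)$ components of the factors and their ranks.

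(2) We can work on $T\times\Lambda$. The ratio $\DD(G\otimes\ell^c)\otimes\DD(G)^{-1}$ is trivialized along $T$. Hence it is $\exp\gamma$, for a class $\gamma$ of degree $1$ without constant term in the $\eta_i$. The derivatives $\partial\gamma/\partial\eta_i$ are the components of its Atiyah class relative to $T$. The Atiyah class of a determinant is the trace of the Atiyah class \cite{STV}, and the $i$-th component of the Atiyah class of $G\otimes\ell^c$ is multiplication by $c\sigma_i$. Thus $\partial\gamma/\partial\eta_i=c\kappa_i(G\otimes\ell^c)=c\kappa_i(G)$, which determines $\gamma$.
\end{proof}

\subsection{A product formula}
We need the usual splitting of the theta bundle in a form which is functorial for derived families.

\begin{Lemma}\label{product}
Let $X$ be a classical stack of finite type. Let $\EE$ be a family over $X$ of sheaves of class $e$, with fixed determinant and without zero dimensional subsheaves. Let $T$ be quasi-smooth of finite type, and let $V$ be a family over $T$ of perfect complexes of class $v$ with fixed determinant. Then
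$$\DD(V\otimes\EE)\simeq\Theta_e(V)\boxtimes\Theta_v\qquad\text{on }T\times X.$$
For any finite diagram of such pairs $(T,V)$, these isomorphisms can be chosen compatibly with pullback.
\end{Lemma}
\begin{proof}
For $N\gg0$ the kernel $\mathcal G$ of $\pi_*(\EE(N))\boxtimes\oo(-N)\to\EE$ is locally free, say of rank $q$. For $N'\gg N$ the maps $\oo(-N')^{q-1}\to\mathcal G$ form a vector bundle over $X$. Let $X'$ be the open subset of maps which drop rank only at finitely many points. A map outside $X'$ drops rank somewhere on each of arbitrarily many fixed ample curves. So the fibrewise codimension of the complement of $X'$ tends to infinity with $N'$.

Over $X'$ the cokernel is $I_Z\otimes\mathcal M$, with $\mathcal M$ a line bundle and $Z$ finite and flat over $X'$. Thus $\EE$ is built by exact sequences from $\mathcal M|_Z$ and from exterior products of vector bundles. Each exterior product contributes to $\DD(V\otimes\EE)$ the product of a line bundle on $T$, functorial in $V$, and a line bundle on $X'$ depending only on the class $v$.

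The same holds for $\mathcal M|_Z$, because $\det V$ is fixed. Indeed for a perfect complex $G$ of rank $s$ on a derived base change of $Z$ there is a functorial isomorphism
$$\det\pi_*G\simeq\operatorname{Nm}(\det G)\otimes(\det\pi_*\oo_Z)^{s}.$$
For vector bundles this is the classical norm formula, pulled back from the stack of vector bundles on $Z/X'$, which is smooth over $X'$. It is compatible with direct sums. Over affine bases it therefore extends to the group completion, which is connective $K$-theory, and so to perfect complexes.

This gives the isomorphisms on $T\times X'$. As $\oo_T$ is bounded, for $N'$ large they extend uniquely to the whole vector bundle. We restrict them to its zero section.
\end{proof}

\section{Virtual Serre duality}\label{serre}

In this section we show that the section $\theta$ can be used as a reproducing kernel.

\subsection{The trace map}
Let $p:T\to U$ be a proper quasi-smooth morphism of derived algebraic spaces. The right adjoint of $Rp_*$ is $p^!=p^*(-)\otimes\omega_{T/U}$. The complex $\omega_{T/U}$ is invertible, and both it and the trace $\Tr:Rp_*\omega_{T/U}\to\oo_U$ commute with base change. See \cite[Section 6.4]{Lu} and \cite[Section 2.2]{AG}.

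\subsection{A fundamental identity}
The following is a derived form of the fact that the transition determinant between two regular sequences has residue $1$, cf.~\cite{SS}.

\begin{Proposition}\label{fund}
Let $T$ be a quasi-smooth derived algebraic space. Let $\KK$ be a perfect complex on $T$ of rank $0$ and amplitude $[0,1]$, and put $\LL=(\det\KK)^{-1}$. Let $i:Z\to T$ be the zero locus of a section of $\KK$, and assume that $Z$ is quasi-smooth. Then $\theta$ factors as $\oo_T\to i_*\oo_Z\to\LL$, and the adjoint map $\oo_Z\to i^!\LL$ is an isomorphism.
\end{Proposition}
\begin{proof}
First step: the universal case. The stack of such complexes is a smooth higher Artin stack \cite{TV}, with the spaces $\mathrm{Mat}_q$ of square matrices as smooth charts. The corresponding chart of the stack of complexes with a section is
$$\Sigma=\{(d,x)\in\mathrm{Mat}_q\times\mathbb A^q\mid dx=0\}.$$
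It has dimension $q^2$, so it is a classical complete intersection. The zero locus of the section is $\Sigma_0=\{x=0\}$, a complete intersection of the same codimension in $\mathrm{Mat}_q\times\mathbb A^q$. Therefore $R\sHom_\Sigma(\oo_{\Sigma_0},\oo_\Sigma)$ is concentrated in degree $0$. By Wiebe's lemma it is freely generated over $\oo_{\Sigma_0}$ by $\det d$ \cite[Section 2.3]{BH}. These factorizations of $\theta$ are unique, so they glue.

Second step: we pull the factorization back to $T$. It remains to see that $R\sHom_\Sigma(\oo_{\Sigma_0},\oo_\Sigma)$ commutes with pullback by the locally defined map $T\to\Sigma$. The restriction of $L_{T/\Sigma}$ to $Z$ is $L_{Z/\Sigma_0}$. It has amplitude $[-1,0]$, since $Z$ is quasi-smooth and $\Sigma_0$ is smooth. So $T\to\Sigma$ is quasi-smooth near $Z$. It thus has finite Tor-amplitude there, which gives the required base change.
\end{proof}

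\begin{Corollary}\label{repro}
Assume in addition that $p:T\to U$ is proper and quasi-smooth, and that $p\circ i$ is an isomorphism. Then there is a trivialization of $i^*(\omega_{T/U}\otimes\LL^{-1})$ such that
$$\Tr(\xi\,\theta)=i^*\xi\in H^j(U,\mathcal M)$$
for all line bundles $\mathcal M$ on $U$ and all $\xi\in H^j(T,\omega_{T/U}\otimes\LL^{-1}\otimes p^*\mathcal M)$.
\end{Corollary}
\begin{proof}
We have $\oo_U=i^!\omega_{T/U}=i^!\LL\otimes i^*(\omega_{T/U}\otimes\LL^{-1})$, which gives the trivialization. The class $\xi\theta$ is the image of $i^*\xi$ under the trace map of $i$. The composition of the trace maps of $i$ and $p$ is the identity.
\end{proof}

\section{Virtually smooth spaces of pairs}\label{pairs}

In this section we replace the Quot scheme of $W$ by a space of maps $W\to E$ which need not be surjective. The stability condition is modelled on Bridgeland stability for surfaces \cite{AB} and on Bradlow pairs, but we use neither theory.

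\subsection{Setup and notation}\label{setup}
Let $2\le r\le s$ and $n=r+s$. We twist $e$ and $v$ by opposite powers of $H$, divide $m$ by $sn$, and absorb the remainder into $L_2$. We can then assume for the rest of the paper that
$$\det e=L_1\otimes H^{rsm},\qquad\det v=L_2\otimes H^{rsm}.$$
Thus $\mu(e)=sm+O(1)$, $\mu(v)=rm+O(1)$, and the determinant of $w=e+v^\vee$ is independent of $m$. We put $\Delta=\Delta(e)$ and $\delta=\Delta/m$, and assume
\begin{equation}\label{range}
C\le\delta\le m/C.
\end{equation}
Implied constants never depend on $m$, $\Delta$ or $C$, and $C$ is chosen last. So $O(\delta)$ is as small a fraction of $m$ as we wish, and $O(m+\delta^2)$ is as small a fraction of $\Delta$ as we wish. From $\chi(v\otimes e)=0$ we get
\begin{equation}\label{deltaw}
\Delta(v)=\frac{hn^2m^2}2-\Delta+O(m),\qquad\Delta(w)=\frac{hs^2m^2}2-\frac{s-r}n\Delta+O(m).
\end{equation}

Let $\lambda=1/(10r)$ and $b=sm-3\delta/(2hn)$. Consider the additive function
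$$\vt(G)=\chi(G)-t\deg G-\beta\rk G.$$
We choose real numbers $t,\beta$ such that $1,t,\beta$ are linearly independent over $\mathbb Q$, and
$$|t+(r-\lambda)m|<1,\qquad\vt(e)=-B,\qquad |B-B_0m|<1.$$
Here $B_0$ is a large constant, which is fixed in \ref{dompf}.

Put $\Delta'(G)=h\mu(G)^2/2-\chi(G)/\rk G$. If $\mu(G)=sm+x$ with $|x|\le sm$, then comparison with $e$ gives
\begin{equation}\label{vt}
\vt(G)/\rk G=\Delta-\Delta'(G)+h(n-\lambda)mx+hx^2/2+O(m).
\end{equation}
By the Hodge index theorem $\Delta'(G)\ge\Delta(G)-O(m)$. The terms in $x$ in \eqref{vt} form an increasing function for $x\ge-sm$. Thus Bogomolov's inequality gives
\begin{equation}\label{low}
\vt(G)\le-\Delta/4<-B\quad\text{if $G$ is semistable and }0\le\mu(G)<b.
\end{equation}

\subsection{Stable pairs}\label{stable}
Let $E$ be a sheaf of class $e$, possibly with torsion, with $\mu_{\min}(E)\ge b$. Every subsheaf $I$ satisfies $\deg I\le hb\rk I+O(\delta)$. We call $I$ \emph{relevant} if $\mu_{\min}(I)\ge0$. By the previous inequality,
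\begin{equation}\label{relevant}
\text{$I$ is relevant if }\deg I\ge hb\rk I-O(\delta).
\end{equation}
Let $W$ be a complex in degrees $\le0$, and $\phi:W\to E$ a morphism; it factors through the sheaf $H^0(W)$. A \emph{subpair} of $(E,\phi)$ consists of a subsheaf $I$ and a number $\iota\in\{0,1\}$, with $\im\phi\subset I$ if $\iota=1$. Its \emph{weight} is $\vt(I)+\iota B$.

\begin{Definition}
Let $X$ be the derived stack of sheaves $E$ of class $e$ with fixed determinant such that $\mu_{\min}(E)\ge b$, and $\vt(I)\le0$ for all relevant $I\subset E$. A pair $(E,\phi)$ is \emph{stable} if $\mu_{\min}(E)\ge b$ and all relevant subpairs have weight $\le0$. In this case $E\in X$.
\end{Definition}

In a bounded family of sheaves, the relevant subsheaves with $\vt\ge-B$ have finitely many Hilbert polynomials, by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. Moreover
\begin{equation}\label{maximal}
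\text{a relevant subpair of maximal weight has }\mu_{\min}(I)\ge b.
\end{equation}
Otherwise, by \eqref{low}, we would increase the weight by removing the last Harder--Narasimhan quotient of $I$ and putting $\iota=0$. The same holds if we maximize $\vt$ over relevant subsheaves. By \eqref{relevant} such a subsheaf remains relevant under specialization. So the conditions in the definition are open.

\begin{Proposition}\label{stacks}
For $g=e$ or $v$, let $\NN(g)$ be the derived stack of sheaves of class $g$ with fixed determinant which satisfy $\mu_{\min}\ge\mu(g)-2\delta$, and whose subsheaves $T$ of dimension $\le1$ satisfy $\chi(T)\le(\mu(g)-\lambda m/2)\deg T$. Then $\NN(g)$ is a classical, irreducible, local complete intersection stack of finite type. The complement of the stable locus has codimension at least $2$.
\end{Proposition}
This is proved in the Appendix. Note that $X$ is open in $\NN(e)$. Sections of line bundles on $X$ and on $\NN(v)$ are the same as sections on their stable loci.

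\begin{Lemma}\label{hom}
Let $(E,\phi)$ be stable, $E'\in X$ and $\alpha:E\to E'$. If $\alpha\phi=0$, then $\alpha=0$. If $(E',\alpha\phi)$ is stable, then $\alpha$ is an isomorphism.
\end{Lemma}
\begin{proof}
The image $J$ of $\alpha$ has $\mu_{\min}(J)\ge b$, and the kernel $I$ is relevant by \eqref{relevant}. We have $\vt(I)+\vt(J)=-B$. In the first case $\vt(I)\le-B$ and $\vt(J)\le0$, so $\vt(J)=0$. This implies $J=0$, by the choice of $t$ and $\beta$. In the second case we get $I=0$ in the same way, and $E$ and $E'$ have the same class.
\end{proof}

Let $Y$ be a quasi-smooth derived scheme of finite type. A family $W$ over $Y$ of perfect complexes of class $w$ is \emph{admissible} if each $W_y$ is in degrees $\le0$, and $\RHom(W_y,E)$ is in degrees $0,1$ for all $E\in X$. By Serre duality a family of stable bundles is admissible.

Let $Q(W)\to Y$ be the derived stack of stable pairs, the determinant of $E$ \emph{not} being fixed. Write $E=\ov E\otimes\ell_\ve^{1/r}$ as in \ref{picard}. Then $Q(W)$ is open in the total space of the complex $R\pi_*(W^\vee\otimes\EE\otimes\ell^{1/r})$ over $Y\times X\times\Lambda$. In particular it is quasi-smooth over this product. Define $F$ by the triangle $F\to W\to E$, and put $V=F^\vee$; it has class $v$.

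\begin{Proposition}\label{proper}
\begin{enumerate}
\item $Q(W)$ is a derived algebraic space, proper and quasi-smooth over $Y$.
\item On $Q(W)\times_YQ(W)$ the complex $R\pi_*(V_1\otimes E_2)$ has amplitude $[0,1]$. The diagonal is the zero locus of its section $F_1\to W\to E_2$.
\item $\omega_{Q(W)/Y}\simeq\DD(V\otimes E)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
For any $E'\in X$, the complex $\RHom(F,E')$ is the cone of $\RHom(E,E')\to\RHom(W,E')$. So it is in degrees $0,1$, by admissibility and Lemma \ref{hom}. A null-homotopy of $F_1\to E_2$ is the same as a morphism $E_1\to E_2$ under $W$, and this is an isomorphism by the same lemma. This proves (2). It also shows that the diagonal is a closed embedding, so that $Q(W)$ is a separated algebraic space over $Y$.

For properness we adapt Langton's argument \cite[Theorem 2.B.1]{HL}. Let $R$ be a complete discrete valuation ring with algebraically closed residue field, and take a stable pair over its fraction field. Langton's theorem, applied to the Harder--Narasimhan factors, extends the sheaf to a flat family whose special fibre $E_0$ has $\mu_{\min}\ge b$. After rescaling, $\phi$ extends too. We regard pairs and subpairs as objects of the abelian category of triples $(E,U,U\otimes H^0(W)\to E)$, with $U$ an $R$-module. By the choice of $t,\beta$, a subquotient of weight zero of the special fibre is either zero or everything.

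Suppose that the maximal weight $M$ of a relevant subpair of $E_0$ is positive, attained by $I$. Replace the family by the kernel of its map to $E_0/I$. The new special fibre is an extension $0\to E_0/I\to E_0'\to I\to0$, and has $\mu_{\min}\ge b$ by \eqref{maximal}. Let $J\subset E_0'$ be relevant of maximal weight $M'$. Let $J_1$ be its image in $I$, and $J_2\subset E_0$ the preimage of $J\cap(E_0/I)$. Both are relevant, by \eqref{maximal} and \eqref{relevant}. The sum of their weights is $M'+M$, so $M'\le M$. If equality holds, then $J_1=I=J_2$, and $J$ splits the extension.

The positive maximal weights which occur lie in a finite set, since ranks and degrees are bounded. If the process did not stop, all steps from some point on would split. As in \cite{HL}, the successive quotients would then be flat over the Artinian quotients of $R$. They would define a flat subpair over $R$ of positive weight. Its generic fibre is relevant by \eqref{relevant}, which contradicts stability. This proves (1).

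Finally let $i$ be the diagonal. From $i^!\mathrm{pr}_1^!\oo=\oo$ we get $i^!\oo=\omega_{Q(W)/Y}^{-1}$. By (2) and Proposition \ref{fund} we also have $i^!\oo\otimes\DD(V\otimes E)\simeq\oo$. This proves (3).
\end{proof}

\subsection{The dualizing sheaf}\label{dual}
Let $Y$ be a smooth connected projective curve, and let $W$ be an admissible family over $Y\times\Lambda$ with all $\kappa_i(W)=0$. There are two maps from $Q(W)$ to $\Lambda$, namely the projection $\eta$ and the map $\ve$. We put
$$Q=\{\ve=\eta\}\subset Q(W).$$
If $W$ is pulled back from a family over $Y$, then $\kappa_i(W)=0$ because $H^2(\oo_Y)=0$, and $Q$ is just the space of stable pairs of that family. In general we assume that $W$ has fixed determinant. Then on $Q$ we have $E=\ov E\otimes\ell_\eta^{1/r}$ and $V=\ov V\otimes\ell_\eta^{1/s}$. Define
$$c=\frac1r-\frac r{s^2},\qquad\wt\Theta_v=\DD(V_*\otimes\EE\otimes\ell^c)\quad\text{on }X\times\Lambda.$$
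By Lemmas \ref{twist} and \ref{product}, $\wt\Theta_v$ is independent of $V_*$ up to isomorphism.

\begin{Lemma}\label{omega}
$Q$ is proper and quasi-smooth over $Y$, and $\omega_{Q/Y}\simeq\Theta_e(\ov V)\otimes(\ov E,\eta)^*\wt\Theta_v$.
\end{Lemma}
\begin{proof}
The two maps $Q(W)\to Y\times\Lambda$ given by $\eta$ and by $\ve-\eta$ are proper and quasi-smooth. They have the same relative dualizing sheaf, because $\omega_\Lambda$ is trivial up to shift. Base change for the second map gives the first assertion, and also $\omega_{Q/Y}\simeq\DD(V\otimes E)$. Since $\kappa_i(V)+\kappa_i(E)=\kappa_i(W)=0$, Lemma \ref{twist} gives
$$\DD(V\otimes E)\simeq\DD(\ov V\otimes\ov E)\otimes\exp\Big(\big(\tfrac1r+\tfrac1s\big)(s-r)\sum\eta_i\kappa_i(\ov E)\Big).$$
The coefficient equals $cs$. We conclude by Lemma \ref{product} and Lemma \ref{twist}.
\end{proof}

\begin{Lemma}\label{fixed}
Let $z\in Y$, and let $U$ be a quasi-smooth derived algebraic space. Let $F'\to W_z\to E'$ be a family of stable pairs over $U\times\Lambda$, and assume that its classifying map $j:U\times\Lambda\to Q(W)_z$ satisfies $\ve\circ j=-\frac rs\eta$. On $Q_z\times U$ consider the sections $F\to W\to E'$ of $R\pi_*(V\otimes E')$ and $F'\to W\to E$ of $R\pi_*(F'^\vee\otimes E)$. The zero locus of each maps isomorphically to $U$. It is the graph of $j(-,0)$.
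\end{Lemma}
\begin{proof}
By Proposition \ref{proper}(2) either zero locus is $Q_z\times_{Q(W)_z}(U\times\Lambda)$. This is the zero locus of $\eta-\ve\circ j=(1+\frac rs)\eta$ in $U\times\Lambda$, which is $U$.
\end{proof}

\subsection{General bundles}
The last input is the following, also proved in the Appendix.

\begin{Proposition}\label{general}
There is an open set $\WW\subset\ov M(w)$ of stable vector bundles, with complement of codimension at least $2$, with the following properties.
\begin{enumerate}
\item For every $W\in\WW$ and every stable pair $W\to E$, the complex $V$ is a sheaf in $\NN(v)$.
\item A very general $V\in M(v)$ arises in this way.
\end{enumerate}
\end{Proposition}
In particular $X$ is not empty.

\section{Vanishing and strange duality}\label{sd}

\subsection{Main theorems}

\begin{Theorem}[strange duality]\label{main}
Let $S$ be a smooth connected complex projective surface with $H^1(\oo_S)=0$. Fix an ample line bundle $H$, line bundles $L_1,L_2$ and integers $2\le r\le s$. There is a constant $C$ with the following property. Let $m>0$, and let $e$, $v$ be classes of ranks $r$, $s$ and determinants $L_1$, $L_2\otimes H^m$, such that
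$$\chi(v\otimes e)=0,\qquad Cm\le\Delta(e)\le m^2/C.$$
Then $\SD:H^0(M(v),\Theta_e)^\vee\to H^0(M(e),\Theta_v)$ is an isomorphism.
\end{Theorem}

We return to the normalization of \ref{setup}. The section $\theta$ is defined on the open substack of $\NN(v)\times X$ where $R\Gamma(V\otimes E)$ is in degrees $0,1$. This contains all pairs of stable sheaves, so $\theta$ extends to $\NN(v)\times X$. Let
$$\SD_X:H^0(M(v),\Theta_e)^\vee\longrightarrow H^0(X,\Theta_v)$$
be the resulting map.

\begin{Theorem}[vanishing]\label{vanish}
We have $H^i(X,\Theta_v)=0$ for all $i>0$, and $\SD_X$ is surjective.
\end{Theorem}

\begin{Lemma}\label{enough}
To prove Theorem \ref{main} it is enough to show that $\SD_X$ is bijective.
\end{Lemma}
\begin{proof}
The stable locus of $X$ is a nonempty open subset of the integral stack of stable sheaves. By Proposition \ref{stacks}, restriction gives an injection $H^0(M(e),\Theta_v)\to H^0(X,\Theta_v)$. Its composition with $\SD$ is $\SD_X$.
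\end{proof}

Note that the pushforward of $\wt\Theta_v$ to $X$ has a finite filtration with graded pieces
\begin{equation}\label{filtr}
\Theta_v\otimes{\textstyle\bigwedge^a}H^2(\oo_S)^\vee[a],\qquad0\le a\le p_g.
\end{equation}

\subsection{Proof of Theorem \ref{vanish}}
The stack $X$ is a quotient stack of finite type, so it has finite cohomological dimension.

First step: a space of sections. Let $A=\oo(-N)$ with $N\gg0$. The maps $u:A\to E$ with $E\in X$ form a vector bundle over $X$. Let $U$ be the open subset where $(E,u)$ is stable; it is an algebraic space by Lemma \ref{hom}. If $u\notin U$, then $u$ factors through a relevant $I\subset E$ with $\vt(I)>-B$. These $I$ form a bounded family, and $E/I$ has positive dimension, so $\chi((E/I)(N))$ tends to infinity with $N$. Hence so does the fibrewise codimension of the complement of $U$. For $N$ large, therefore,
\begin{equation}\label{inj}
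H^i(X,\Theta_v)\to H^i(U,\Theta_v)\quad\text{is injective for all }i.
\end{equation}

Second step: a degeneration. Fix $W_*\in\WW$. Over $\PP^1\times\Lambda$ consider the family
$$W=W_*\oplus\big[A\boxtimes\oo_{\PP^1}(-1)\to A\boxtimes\oo_{\PP^1}\big]\otimes\ell^{-1/s}.$$
Here the two-term complex is in degrees $-1,0$, and its differential vanishes exactly over $0\in\PP^1$. This family is admissible and has fixed determinant, and $\kappa_i(W)=0$ by Lemma \ref{twist}. Let $Q\to\PP^1$ be as in \ref{dual}. Its fibre $Q_\infty$ is $Q(W_*)$, so $\ov V$ maps $Q_\infty$ to $\NN(v)$.

On $Q\times X$ the complex $R\pi_*(\ov V\otimes\EE)$ has amplitude $[0,1]$, as we saw in the proof of Proposition \ref{proper}. By Lemma \ref{product} its section $\theta$ is a section of $\Theta_e(\ov V)\boxtimes\Theta_v$. We choose this identification so that on $Q_\infty\times X$ it is pulled back from $\NN(v)\times X$.

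Let $i\ge0$ be such that $H^a(X,\Theta_v)=0$ for all $a>i$. By \eqref{filtr} every $\xi\in H^i(X,\Theta_v)$ has a unique lift $\wt\xi\in H^i(X\times\Lambda,\wt\Theta_v)$. We pull it back to $Q$. By Lemma \ref{omega} we can form
$$\Tr(\wt\xi\,\theta)\in H^i(\PP^1\times X,\oo\boxtimes\Theta_v)=H^i(X,\Theta_v).$$
This defines an endomorphism $\Phi$ of $H^i(X,\Theta_v)$. By base change it can be computed on any fibre of $Q$.

Third step: the fibre over $0$. Here
$$W=W_*\oplus(A\oplus A[1])\otimes\ell^{-1/s}.$$
For $(E,u)\in U$, the map $u$ on the summand $A$ and zero on the other summands define a stable pair $W\to E\otimes\ell^{-1/s}$. This is a family over $U\times\Lambda$ with $\ve=-\frac rs\eta$. Moreover $V\otimes\EE\otimes\ell_\eta^{-1/s}=\ov V\otimes\EE$. So Lemma \ref{fixed} and Corollary \ref{repro} apply to $Q_0\times U\to U$. They show that $\Phi(\xi)|_U$ is the image of $\xi|_U$ under an automorphism of $\Theta_v|_U$. By \eqref{inj}, $\Phi$ is injective.

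Fourth step: the fibre over $\infty$. The stacks $\NN(v)$ and $X$ are classical, so on their product $\theta=\sum g_a\otimes f_a$, with $g_a\in H^0(\NN(v),\Theta_e)$ and $f_a$ in the image of $\SD_X$. Thus
$$\Phi(\xi)=\sum_a\Tr_{Q_\infty}(g_a\,\wt\xi)\,f_a.$$
The coefficients lie in the $i$-th cohomology of a point. If $i>0$ we get $\Phi=0$, hence $H^i(X,\Theta_v)=0$. The vanishing follows by descending induction. If $i=0$, then $\Phi$ embeds $H^0(X,\Theta_v)$ in its finite dimensional subspace $\im\SD_X$. So $\SD_X$ is surjective.\qed

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{enough} and Theorem \ref{vanish} it remains to show that $\SD_X$ is injective. Choose very general bundles $V_1,\dots,V_N\in M(v)$ such that the evaluations at these points form a basis of $H^0(M(v),\Theta_e)^\vee$. Let $g_1,\dots,g_N$ be the dual basis. We have to show that the sections $\theta(V_a,-)$ on $X$ are linearly independent.

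By Proposition \ref{general}, $V_a$ comes from a stable pair $W_a\to E_a$ with $W_a\in\WW$. The complement of $\WW$ in the irreducible projective variety $\ov M(w)$ has codimension at least $2$. So there is a smooth connected projective curve $Y\to\WW$ with points $z_a$ mapping to $W_a$. By Tsen's theorem it carries a family $W$. Let $Q\to Y$ be its space of stable pairs. Then $\ov V$ maps all of $Q$ to $\NN(v)$, and Lemma \ref{omega} gives a pairing
$$H^0(\NN(v),\Theta_e)\otimes H^0(X\times\Lambda,\wt\Theta_v)\to H^0(Y,\oo_Y)=\C,\qquad\langle g,f\rangle=\Tr(gf).$$

Let $\wt\theta_a\in H^0(X\times\Lambda,\wt\Theta_v)$ be the section given by $R\pi_*(V_a\otimes\EE\otimes\ell^c)$. We compute $\langle g,\wt\theta_a\rangle$ on the fibre over $z_a$. By stability $\Ext^2(V_a^\vee,W_a)=0$. Hence the map $V_a^\vee\to W_a$ extends over $\Lambda$ to a map
$$F'=V_a^\vee\otimes\ell^{r/s^2}\to W_a.$$
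Its cone is a family of stable pairs over $\Lambda$ with $\ve=-\frac rs\eta$. Moreover $F'^\vee\otimes E=V_a\otimes\ov E\otimes\ell_\eta^c$. By Lemma \ref{fixed} and Corollary \ref{repro}, with $U$ a point, $\langle g,\wt\theta_a\rangle$ is a nonzero multiple of $g(V_a)$.

Thus the matrix $\langle g_{a'},\wt\theta_a\rangle$ is diagonal and invertible, and the $\wt\theta_a$ are linearly independent. By Theorem \ref{vanish} and \eqref{filtr}, the restriction $H^0(X\times\Lambda,\wt\Theta_v)\to H^0(X,\Theta_v)$ is injective. It sends $\wt\theta_a$ to a nonzero multiple of $\theta(V_a,-)$, if we choose the identifications with $\wt\Theta_v$ as in Lemmas \ref{twist} and \ref{product}.\qed

\begin{Corollary}
In the range of Theorem \ref{main} we have
$$h^0(M(v),\Theta_e)=h^0(M(e),\Theta_v)=\chi(X,\Theta_v).$$
The sections $\theta(V,-)$ with $V\in M(v)$ span $H^0(M(e),\Theta_v)$, and the sections $\theta(-,E)$ with $E\in M(e)$ span $H^0(M(v),\Theta_e)$.\qed
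\end{Corollary}

\begin{Remark}
The theorem does not assert that these spaces are nonzero. They are nonzero exactly when $V\otimes E$ has no cohomology for general $V$ and $E$. This holds for instance if $e$ and $v$ are multiples of classes of rank one. Indeed one can then specialize, in the irreducible stacks $\NN(e)$ and $\NN(v)$, to direct sums of twisted ideal sheaves of general points.
\end{Remark}

\appendix
\section{Dimension estimates}

We prove Propositions \ref{stacks} and \ref{general}. The estimates are in the tradition of \cite[Chapter 9]{HL}. Dimensions are taken in the stack of coherent sheaves, and all ranks are at most $n$. Fix $k>0$ such that $kH$ and $kH-K$ are very ample, and let $\Gamma\in|kH|$ be general.

\subsection{Filtered sheaves}

\begin{Lemma}\label{flag}
Consider sheaves $G$ of class $g$ with an increasing filtration with factors $G_1,\dots,G_l$. Assume that each factor is torsion free or semistable of dimension $1$, the latter ones having total degree $d$. Assume that the Harder--Narasimhan slopes of each torsion free factor lie in an interval of length $y_0$, and that $\mu_{\max}(G_j)-\mu_{\min}(G_i)\le y_1$ for torsion free factors with $i\le j$. For given classes of the factors, these $G$ form a family of dimension at most
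$$-\chi(g,g)+\sum_{i<j}\chi(G_i,G_j)+O(1+y_1+y_0^2+d^2).$$
\end{Lemma}
\begin{proof}
The complex $\mathfrak g=R\sHom(G,G)$ is filtered, with pieces $R\sHom(G_i,G_j)$. Let $\mathfrak p$ and $\mathfrak n$ be the parts with $i\ge j$ and $i>j$. The Kodaira--Spencer map of a family of filtered sheaves factors through $H^1(\mathfrak p)$. By generic smoothness the dimension is at most the value, at a general point, of
$$\dim\im\big(H^1(\mathfrak p)\to H^1(\mathfrak g)\big)-h^0(\mathfrak g)=-\chi(\mathfrak p)+h^2(\mathfrak p)-h^0(\mathfrak g/\mathfrak p).$$
The dual of $\mathfrak p$ is $\mathfrak g/\mathfrak n$; let $\mathcal H$ be its cohomology sheaf in degree $0$. Then
$$h^2(\mathfrak p)=h^0(\mathcal H(K))\le h^0(\mathcal H(\Gamma))\le h^0(\mathcal H)+h^0(\mathcal H(\Gamma)|_\Gamma).$$
We have $h^0(\mathcal H)\le h^0(\mathfrak g/\mathfrak p)+\sum\hom(G_i,G_i)$. Also $\mathcal H$ is filtered by subsheaves of the $\sHom(G_i,G_j)$ with $i\le j$. So the dimension exceeds $-\chi(\mathfrak p)$ by at most
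$$\sum_i\hom(G_i,G_i)+\sum_{i\le j}h^0\big(\sHom(G_i,G_j)(\Gamma)|_\Gamma\big).$$
The first sum is $O(1+y_0^2+d^2)$, by the Le Potier--Simpson bound \cite[Section 3.3]{HL} for the torsion free factors and by Jordan--H\"older filtrations for the others. In the second sum, a term with two torsion free factors is $O(1+y_1)$ by the Grauert--M\"ulich theorem \cite[Section 3.1]{HL}. The other terms are lengths of finite sheaves, with sum $O(d^2)$.
\end{proof}

Let $G$ be torsion free of rank $\rho$, and $y\ge0$. We call $G$ \emph{$y$-balanced} if every subsheaf $N$ of rank $j$, $0<j<\rho$, satisfies
$$j\,(\mu(G)-\mu(N))\ge\min(j,\rho-j)\,y.$$
We call $G$ \emph{$y$-decomposable} if it has a filtration with at least two factors, all torsion free and semistable with slopes within $y$ of $\mu(G)$, which either has exactly two factors or is the Harder--Narasimhan filtration.

\begin{Lemma}\label{decomp}
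\begin{enumerate}
\item If the Harder--Narasimhan slopes of $G$ are within $y$ of $\mu(G)$, then $G$ is $y$-balanced or $y$-decomposable.
\item For a filtration as above there is a number $\rho'$ with $1\le\rho'\le\rho$ such that
$$\sum_{i<j}\chi(G_i,G_j)\le-\rho\rho'\big(\Delta(G)-hy^2/2\big)+O(1+y).$$
\item If $\Delta(g)\ge hy^2/2$, the $y$-decomposable sheaves of class $g$ form a family of dimension at most $-\chi(g,g)-\rho(\Delta(g)-hy^2/2)+O(1+y)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) We can assume that $G$ is semistable and not $y$-balanced. Choose $N$ minimizing $j(\mu(G)-\mu(N))/\min(j,\rho-j)$; we can take it saturated, and the minimum lies in $[0,y)$. The function $\min(j,\rho-j)/j$ is nonincreasing. So minimality implies that $N$ and $G/N$ are semistable. Their slopes are within $y$ of $\mu(G)$.

(2) Put $r_i=\rk G_i$, $\Delta_i=\Delta(G_i)\ge0$ and $x_i=\nu(G_i)-\nu(G)$. Write $x_i=a_iH+x_i'$ with $x_i'H=0$. Then $\rho\Delta(G)=\sum r_i(\Delta_i-x_i^2/2)$. By Riemann--Roch the left hand side equals
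$$-\rho^2\Delta(G)+\sum r_i^2\Delta_i+O\Big(1+\sum\|x_i\|\Big).$$
Let $q=\max(\rho/2,r_1,\dots,r_l)$ and $\rho'=\rho-q$. Then $\sum r_i^2\Delta_i\le q(\rho\Delta(G)+\sum r_ix_i^2/2)$. From $|a_i|\le y$ and $\sum r_ia_i=0$ we get $\sum r_ia_i^2\le\rho\rho'y^2/q$. This is clear if $q=\rho/2$, and if $q=r_j$ it follows from $|a_j|\le\rho'y/q$. Finally the negative definite terms $x_i'^2$ absorb the terms $O(\|x_i'\|)$.

(3) follows from (2) and Lemma \ref{flag}.
\end{proof}

\subsection{Proof of Proposition \ref{stacks}}
We prove it for any class $g$ of rank $\rho\ge2$ with $\Delta(g)\ge\Delta/2$ whose determinant is one of finitely many, up to powers of $H$. Let $T$ be the torsion subsheaf of a sheaf in $\NN(g)$, and $G$ the quotient. Then $T$ is pure of degree $d=O(\delta)$, and the Harder--Narasimhan slopes of $G$ are $\mu(g)+O(\delta)$. Since $\chi(T)$ is bounded above, $\chi(G)$ is bounded below. So the sheaves $G$, and then the sheaves $T$, form bounded families.

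Riemann--Roch gives
$$\chi(T,G)\le-\lambda md+O(d^2),\qquad\Delta(G)=\Delta(g)+\chi(T,G)/\rho^2+O(d^2).$$
Apply Lemma \ref{flag} to the Harder--Narasimhan filtrations of $T$ and $G$, with $y_0=y_1=0$. If $G$ is not semistable, Lemma \ref{decomp}(2) and $\Delta(G)\ge-O(\delta^2)$ show that the dimension exceeds $-\chi(g,g)$ by at most
$$\chi(T,G)-\rho\Delta(G)+O(\delta^2)\le-\Delta/2.$$
If $G$ is semistable and $T\neq0$, it exceeds it by at most $\chi(T,G)+O(d^2)\le-\lambda m/2$. Strictly semistable torsion free sheaves are $0$-decomposable, so Lemma \ref{decomp}(3) applies to them.

By \ref{moduli} the truncation of $\NN(g)$ thus has the virtual dimension, and the complement of the stable locus has dimension at least $2$ less. A quasi-smooth stack whose truncation has the virtual dimension is a classical local complete intersection. In particular it has pure dimension, so the stable locus is dense.\qed

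\subsection{Proof of Proposition \ref{general}(1)}
Put $y=sm-\delta$. By \eqref{deltaw} we have $n(\Delta(w)-hy^2/2)\ge\Delta$. So the $y$-decomposable sheaves of class $w$ have dimension at most $-\chi(w,w)-\Delta/2$. Call a $y$-balanced $W$ \emph{degenerate} if there is a stable pair $\phi:W\to E$ whose image $I$ has rank $\rho<r$. We claim that
\begin{equation}\label{degen}
\text{the degenerate $W$ have dimension at most }-\chi(w,w)-B/2.
\end{equation}

Let $T$ be the torsion of $I$, of degree $d=O(\delta)$, and put $I_1=I/T$, $N=\ker\phi$. As $W$ is balanced, $\mu_{\min}(I)\ge y-O(1)$. So $I$ is relevant, and $\vt(I)\le-B$. We apply Lemma \ref{flag} to the filtration of $W$ whose factors are $N$, the Harder--Narasimhan factors of $T$, and $I_1$.

If $\rho=0$, then $\chi(N,T)=n\chi(T)+O(d^2)\le n(td-B)+O(d^2)$, and $y_0,y_1=O(d)$. This gives the bound \eqref{degen} in this case.

Let $\rho>0$, and write $\mu(I)=sm+u/(hnm)$. Then $u=O(\Delta)$, and $\mu_{\min}(E)\ge b$ gives
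$$u\le\frac{3(r-\rho)}{2\rho}\Delta+O(m).$$
The slopes of $I_1$ are $sm+O(\delta)$. Since $W$ is balanced,
$$\mu_{\max}(N)\le\mu(w)-\rho y/(n-\rho)=\mu(N)+O(\delta).$$
So the error term in Lemma \ref{flag} is $O(m+\delta^2)$; we suppress such terms in the next formulas. We have $\chi(N,I)=\chi(W,I)-\chi(I,I)$ and $\chi(T)\le0$. Riemann--Roch, the Hodge index theorem and \eqref{deltaw} give
\begin{align*}
\big(\chi(N,I)+\chi(T,I_1)\big)/\rho&\le n\big(h\mu(I)^2/2-\Delta(w)\big)-(n-2\rho)\Delta'(I)\\
&=su+(s-r)\Delta-(n-2\rho)\Delta'(I).
\end{align*}
Bogomolov's inequality gives $\Delta'(I)\ge\Delta'(I_1)\ge0$. So if $u\le-\Delta$, the last expression is at most $-r\Delta$. If $u\ge-\Delta$, we use instead $\Delta'(I)\ge\Delta+(1-\lambda/n)u$, which follows from \eqref{vt}. We obtain the upper bound
$$-2(r-\rho)\Delta+(2\rho-r)u+\lambda|u|\le-\tfrac12(r-\rho)\Delta+\tfrac3{20}\Delta\le-\Delta/3.$$
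This proves \eqref{degen}.

Let $\WW$ be the complement in $\ov M(w)$ of the closure of the set of sheaves which are $y$-decomposable, degenerate or not locally free. This set is constructible, since only finitely many classes of factors occur, and it has codimension at least $2$. By Lemma \ref{decomp}(1) the bundles in $\WW$ are $y$-balanced, hence stable.

Let $W\in\WW$ and let $\phi:W\to E$ be stable. Then $E$ has projective dimension at most $1$ and $\phi$ is generically surjective. The triangle $E^\vee\to W^\vee\to V$ shows that $V$ is a sheaf. It has no zero dimensional subsheaves, because $V^\vee=F$ is in degrees $0,1$. The map $W^\vee\to V$ is generically surjective and $W^\vee$ is $y$-balanced, so
$$\mu_{\min}(V)\ge ry/s-O(1)\ge\mu(v)-2\delta.$$
For a pure sheaf $T$ of dimension $1$ put $T^D=\mathcal Ext^1(T,\oo_S)$. Then
\begin{equation}\label{TD}
\chi(T)+\chi(T^D)=-Kc_1(T)=O(\deg T).
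\end{equation}
An inclusion $T\subset V$ dualizes to a map $\coker\phi\to T^D$ with finite cokernel. The kernel of the induced map $E\to T^D$ contains $\im\phi$, and it is relevant because $W$ is balanced. Stability gives $\vt(T^D)\ge0$. Hence $\chi(T)\le((r-\lambda)m+O(1))\deg T$, and $V\in\NN(v)$.\qed

\subsection{Proof of Proposition \ref{general}(2)}\label{dompf}
Put $f'=v^\vee(k)$ and $e'=w-f'$. Then $\Delta(e')=\Delta+O(m)$ and
\begin{align*}
\chi(f',e')&=-rsnkhm+O(1),\\
\chi(e',f')&=-rsn(kh-KH)m+O(1)<0.
\end{align*}

First step: we show that general $V\in M(v)$ and $E'\in M(e')$ have the following properties.
\begin{enumerate}
\item[(a)] $h^0(V(-k)\otimes E')=O(m)$, with a constant independent of $B_0$.
\item[(b)] Every quotient $T$ of $V(-k)$ or $E'$ of dimension $\le1$ and degree $O(\delta)$ has $\chi(T)\ge\frac m2\deg T$.
\item[(c)] $\vt(I)\le0$ for all $I\subset E'$ with $\mu_{\min}(I)\ge0$.
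\end{enumerate}
These conditions are open, the last one by the argument in \ref{stable}. The stacks $\NN(v)$ and $\NN(e')$ are irreducible. So we can check the conditions for
$$V=\bigoplus_{i=1}^sI_{Z_i}\otimes A_i,\qquad E'=\bigoplus_{j=1}^rI_{Z'_j}\otimes A'_j.$$
Here $c_1(A_i)=rmH+O(1)$ and $c_1(A'_j)=smH+O(1)$, and $Z_i$, $Z'_j$ consist of $\Delta(v)+O(1)$, respectively $\Delta(e')+O(1)$, general points.

We have $h^0(A_i\otimes A'_j(-k))=|Z_i|+|Z'_j|+O(m)$ by \eqref{deltaw}. General points impose independent conditions as long as sections remain, which gives (a). A curve of degree $d$ contains only $O(d^2)$ of the points. So a quotient of degree $d$ of a summand has $\chi\ge(rm-O(d))d$, and (b) follows by filtering. For (c), note that $\vt(I_{Z'_j}\otimes A_j')=-B/r+O(m)$, with a constant independent of $B_0$. This is negative for $B_0$ large. Let $I$ maximize $\vt$. As in \eqref{maximal} it has $\mu_{\min}(I)\ge b$. So its graded pieces in the summands are zero, or have quotients of degree $O(\delta)$. These quotients have $\vt\ge0$ by (b), and (c) follows.

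Second step. Let $V,E'$ be very general; they are locally free. Take a very general nonsplit extension
$$0\to V^\vee(k)\to W\to E'\to0,$$
which exists because $\chi(e',f')<0$. We claim that the Harder--Narasimhan slopes of $W$ are within $y$ of $\mu(w)$.

Suppose that the maximal destabilizing subsheaf $N$ has $\mu(N)>\mu(w)+y$. Comparing degrees we get $N\cap V^\vee(k)=0$, so $N$ is a subsheaf of $E'$ of slope $\mu(e')-O(\delta)$. By Lemma \ref{decomp} the general $E'$ is $y'$-balanced for any given $y'=O(\delta)$. Thus $N$ has rank $r$. As $N$ is locally free, $T=E'/N$ is pure of degree $O(\delta)$. The extension splits over $N$, so
$$0\neq\Ext^1(T,V^\vee(k))=\Hom(V(-k),T^D).$$
Let $T_1\subset T^D$ be the image of a nonzero map. Then $E'\to T_1^D$ has finite cokernel. By (b) both $T_1$ and $T_1^D$ have $\chi\ge\frac m2\deg T_1$, contradicting \eqref{TD}. The lower bound for the slopes is clear if $r<s$, since $\mu_{\min}(W)\ge-rm-O(1)$. If $r=s$ it follows by applying the same argument to $W^\vee$.

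Third step. The stack of these extensions has dimension at least
$$-\chi(f',f')-\chi(e',e')=-\chi(w,w)-O(m).$$
The fibres of its map to the stack of sheaves have dimension $O(m)$ by (a). So the bundles $W$ form a family of dimension at least $-\chi(w,w)-O(m)$, with a constant independent of $B_0$. We now fix $B_0$ so large that (c) holds and that this dimension exceeds the bound in \eqref{degen}. Then $W$ is not $y$-decomposable. It is therefore $y$-balanced by the second step, and it lies in $\WW$.

Finally embed $V^\vee$ in $V^\vee(k)$ by the equation of $\Gamma$, and put $E=W/V^\vee$. This is an extension of $E'$ by $V^\vee(k)|_\Gamma$, so $\mu_{\min}(E)\ge b$. By Grauert--M\"ulich the subsheaves $T$ of $V^\vee(k)|_\Gamma$ have $\chi(T)\le(-rm+O(1))\deg T$, hence $\vt(T)\le0$. Together with (c) this shows that $E\in X$. Since $W\to E$ is surjective, the pair is stable, and the dual of its kernel is $V$.\qed

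\end{document}
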